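# Every simple separable exact C\*-algebra has a minimal ambient nuclear C\*-algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suzuki proved that the reduced C\*-algebra of an infinite free product group with the approximation property embeds in a nuclear C\*-algebra with no intermediate C\*-algebra. We prove this for every simple separable exact non-nuclear C\*-algebra. The ambient algebra can be taken to be $\mathcal O_2$ or $\mathcal O_2\otimes\mathbb K$, the inclusion is rigid, and there is not even a non-self-adjoint closed subalgebra in between. The same argument proves Ozawa's conjecture on nuclear subalgebras of injective envelopes for all prime antiliminal separable exact C\*-algebras.

## 1. Introduction

A nuclear C\*-algebra $A\supset B$ is a *minimal ambient nuclear C\*-algebra* of $B$ if there is no nuclear $C$ with $B\subset C\subsetneq A$. Every separable exact C\*-algebra embeds in $\mathcal O_2$ [KP]. However, nuclearity does not pass to decreasing intersections [S1], so Zorn's lemma does not produce a minimal ambient algebra.

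If $B$ is non-nuclear, it suffices that $B$ be a *maximal* C\*-subalgebra of $A$, that is, a proper one with no C\*-algebra strictly in between. An inclusion $B\subset A$ is *rigid* if the identity is the only completely positive map $A\to A$ fixing $B$ pointwise.

### Previous results

* Suzuki [S2] found the first examples. If $\Gamma$ is a free product of infinitely many nontrivial countable groups and has the approximation property (AP), then $C^*_r(\Gamma)$ is maximal in $C(X)\rtimes_r\Gamma$ for a generic amenable Cantor action. For exact infinite free products without the AP, he obtained minimality among nuclear algebras.
* Suzuki [S3] later treated $D\rtimes_r\mathbb F_\infty$, where $D$ is simple, separable and nuclear and the action has a nonzero fixed element. These algebras have KK-equivalent rigid embeddings into Kirchberg algebras without intermediate C\*-algebras.
* Amrutam, Glasner and Glasner [AGG, §7] gave further examples, including maximal inclusions $C^*_r(\Gamma)\subset C(\mathbb P^1)\rtimes_r\Gamma$ with nuclear crossed product for certain groups $\Gamma$.

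To my knowledge, all previous examples come from crossed product inclusions and rely on Powers averaging.

A related conjecture of Ozawa [Oz] asserts that for every separable exact $B$ there is a nuclear C\*-algebra between $B$ and its injective envelope $I(B)$. Ozawa proved this for reduced free group C\*-algebras, and Kalantar and Kennedy [KK] for the reduced C\*-algebras of all exact groups. Hasegawa [Has] constructed rigid nuclear embeddings for certain reduced free products.

### New results

Write $\tilde A$ for $A$ if $A$ is unital, and for its unitization otherwise. Put $I(A)=I(\tilde A)$. An *embedding* is an injective \*-homomorphism. It is *nondegenerate* if its image contains an approximate unit of the target.

A separable C\*-algebra is *prime and antiliminal* exactly when it has a faithful irreducible representation whose image contains no nonzero compact operator. This covers every separable simple C\*-algebra other than $M_n$ and $\mathbb K$.

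**Theorem A.** *Let $A$ be a separable simple C\*-algebra with $A\cong A\otimes\mathcal O_\infty$. Let $B$ be prime and antiliminal, and let $\iota\colon B\to A$ be a nondegenerate embedding. There is a norm-continuous path of unitaries $(u_s)_{s\ge0}$ in $\tilde A$ with $u_0=1$ such that*
$$\varphi(b)=\lim_{s\to\infty}u_s\iota(b)u_s^*\qquad(b\in B)$$
*exists and is a nondegenerate embedding with the following properties.*

1. *If $B$ is simple, the only closed subalgebras of $A$ containing $\varphi(B)$, self-adjoint or not, are $\varphi(B)$ and $A$.*
2. *$\varphi$ extends to a \*-isomorphism $I(B)\to I(A)$, and $\varphi(B)\subset A$ is rigid.*

Theorem A assumes no exactness, approximation property or group structure.

**Corollary B.** *Every simple separable exact non-nuclear C\*-algebra $B$ is a rigid maximal C\*-subalgebra of a Kirchberg algebra $A$. In particular, $B$ has a minimal ambient nuclear C\*-algebra. Either of the following can be arranged.*

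* (a) *$A\cong\mathcal O_2$ if $B$ is unital, and $A\cong\mathcal O_2\otimes\mathbb K$ otherwise.*
* (b) *The inclusion is a KK-equivalence, under the necessary condition that $B$ is KK-equivalent to some separable nuclear C\*-algebra.*

**Corollary C.** *For a countable group $\Gamma$, the following are equivalent.*

* (a) *$\Gamma$ is nontrivial, exact and C\*-simple.*
* (b) *$C^*_r(\Gamma)$ is isomorphic to a maximal C\*-subalgebra of $\mathcal O_2$.*
* (c) *$C^*_r(\Gamma)$ is isomorphic to a maximal C\*-subalgebra of some Kirchberg algebra.*

*In this case $\Gamma$ also has a free minimal amenable action on the Cantor set $X$ such that the canonical embedding $C^*_r(\Gamma)\to C(X)\rtimes_r\Gamma$ is asymptotically unitarily equivalent to one with maximal image.*

This covers all exact infinite free products, with or without the AP. It also covers $\mathrm{SL}_3(\mathbb Z)$, which is exact [BO] and C\*-simple [BCH] but lacks the AP [LS].

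**Corollary D.** *Let $B$ be separable, prime and antiliminal.*

* (a) *If $B$ is exact, there is a nuclear C\*-algebra $A$ with $B\subset A\subset I(B)$.*
* (b) *If $B$ is unital, then $I(B)\cong I(\mathcal O_2)$.*

Unlike in [S2], the maximal copy of $C^*_r(\Gamma)$ in Corollary C is a limit of conjugates of the canonical copy. We do not claim that the canonical copy itself is maximal.

### Method

Given $a\in A$ far from $B$ and a target $t\in A$, we move $B$ slightly in the point-norm topology. Afterwards $t$ is approximately a cubic expression in $a$ with coefficients in the moved copy of $B$. The Lipschitz constant of this expression is universal, and this lets countably many moves exclude all intermediate algebras.

The use of a Baire category scheme comes from [S2]. Building a limit from almost commuting unitary paths is in the spirit of [KOS]. The other ingredients are excision [AAP], quasicentral approximate units [Ar], and the familiar device, from Kirchberg's work, of packing a column into one element with almost central Cuntz isometries.

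## 2. Preliminaries

In Sections 2–4, $A$ is as in Theorem A, and $B\subset A$ is a nondegenerate prime antiliminal C\*-subalgebra. Then $A$ is purely infinite, and so it is also prime and antiliminal. We regard $M(B)\subset B^{**}\subset A^{**}$.

For a hereditary C\*-subalgebra $E$ of $A$ or of $B$, let $p_E\in A^{**}$ be its support projection. Every $x\in\overline{EAE}$ satisfies $x=p_Exp_E$.

We use the following standard facts.

**(F1) Excision.** Let $D$ be $A$ or $B$, let $\rho$ be a state on $D$, and let $G\subset D$ be finite and $\eta>0$. There is a nonzero hereditary $E\subset D$ with $\|p_Exp_E-\rho(x)p_E\|<\eta$ for $x\in G$.

Indeed, by Glimm's lemma the state $\rho$ of $\tilde D$ is a limit of pure states. So there is a positive $e\in\tilde D$ of norm one with $\|e(x-\rho(x))e\|<\eta/4$ for $x\in G$ ([AAP]; [BO, 1.4.10 and 1.4.11]). Put $e_0=(e-\frac12)_+$ and $E=\overline{e_0De_0}$.

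**(F2) Matrix cones** (Glimm; see [KR, Proposition 4.10]). A C\*-algebra with an irreducible representation of dimension at least $m$ receives a nonzero \*-homomorphism from $C_0((0,1])\otimes M_m$.

**(F3) Comparison** (see [KR]). Let $g,e$ be positive elements of a simple C\*-algebra, with $e\ne0$, and let $\eta>0$. Then $(g-\eta)_+$ is a finite sum $\sum_j x_j^*e^2x_j$. If the algebra is purely infinite, one summand suffices.

**(F4) Almost central isometries.** For each $m$, there are isometries $s_1,\dots,s_m\in M(A)$ with orthogonal ranges that commute with a given finite subset of $A$ up to a given error. This follows from $A\cong A\otimes\mathcal O_\infty^{\otimes\infty}$ (see [Ro, §7.2]).

An *$m$-frame* in a C\*-algebra $E_0$ is a tuple $(E;r_1,\dots,r_m)$, where $E\subset E_0$ is a nonzero hereditary subalgebra and the $r_i\in E_0$ are contractions with
$$r_i^*r_j=0\quad(i\ne j),\qquad r_i^*r_i\,p_E=p_E .$$

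**Lemma 2.1.** *Every nonzero hereditary subalgebra $E_0$ of $A$ or of $B$ contains an $m$-frame, for every $m$.*

*Proof.* Take a faithful irreducible representation of the larger algebra on $\mathcal H$ whose image contains no nonzero compact operator. Then $E_0$ acts irreducibly on the infinite-dimensional space $\overline{E_0\mathcal H}$. By (F2) there is a nonzero \*-homomorphism $\theta\colon C_0((0,1])\otimes M_m\to E_0$.

Choose positive contractions $g_0,g\in C_0((0,1])$ with $gg_0=g_0$ and $\theta(g_0\otimes e_{11})\neq0$. Put $r_i=\theta(g\otimes e_{i1})$, and let $E$ be the hereditary subalgebra generated by $\theta(g_0\otimes e_{11})$. ∎

**Lemma 2.2.** *In (F1), let $\sigma$ be any positive functional on $D$. One can also arrange that there is a positive contraction $e\in D$ with $ep_E=p_E$ and $\sigma(e)<\eta$.*

*Proof.* Take $E_0$ from (F1) and an $m$-frame $(E';r_1,\dots,r_m)$ in $E_0$ with $m>\|\sigma\|/\eta$. The $r_ir_i^*$ are orthogonal positive contractions, so some $e=r_ir_i^*$ has $\sigma(e)<\eta$.

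Choose a nonzero $c\in E'_+$, and let $E\subset E_0$ be the hereditary subalgebra generated by $r_icr_i^*\ne0$. Then $ep_E=p_E$. The estimate in (F1) passes from $E_0$ to $E$. ∎

The next lemma extends an element supported on an excising projection to an element that almost commutes with a given finite set.

**Lemma 2.3.** *Let $\omega$ be a state on $B$, let $F\subset M(B)$ be finite, and let $\delta>0$. There are $b_1,\dots,b_m\in B$ with the following property. Suppose that $D\supset M(B)$ is a C\*-algebra, $P\in D$ is a projection with $PbP=\omega(b)P$ for all $b\in B$, and $y\in PDP$ is a self-adjoint contraction. Then $\Theta(y)=\sum_jb_jyb_j^*$ satisfies*
$$\|\Theta(y)\|\le1,\qquad \|\Theta(y)P-y\|\le\delta,\qquad \|[\Theta(y),f]\|\le\delta\quad(f\in F).$$

*Proof.* Let $(\pi,\mathcal H,\xi)$ be the GNS triple of $\omega$, extended to $M(B)$. A quasicentral approximate unit of the compact operators [Ar] gives a finite-rank positive contraction $h$ with
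$$\|h\xi-\xi\|<\delta,\qquad \|[h,\pi(f)]\|<\delta\quad(f\in F).$$
After a small perturbation and rescaling, we may assume that $h=\sum_j|\pi(b_j)\xi\rangle\langle\pi(b_j)\xi|$ with $b_j\in B$.

Represent $D$ faithfully on a Hilbert space $\mathcal L$. The hypothesis on $P$ gives an isometry
$$V\colon\mathcal H\otimes P\mathcal L\to\mathcal L,\qquad V(\pi(b)\xi\otimes\zeta)=b\zeta .$$
For $f\in M(B)$ we have $fV=V(\pi(f)\otimes1)$. Applying this to $f^*$ gives $V^*f=(\pi(f)\otimes 1)V^*$.

Letting $b$ run through an approximate unit gives $\langle V(\xi\otimes\zeta),\zeta\rangle=\|\zeta\|^2$. Hence $V(\xi\otimes\zeta)=\zeta$ for $\zeta\in P\mathcal L$.

By the definition of $V$, we have $\Theta(y)=V(h\otimes y)V^*$. Therefore
$$[\Theta(y),f]=V([h,\pi(f)]\otimes y)V^*,\qquad (\Theta(y)-y)\zeta=V((h\xi-\xi)\otimes y\zeta)$$
for $\zeta\in P\mathcal L$. The three estimates follow. ∎

## 3. Moving the subalgebra

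For a 3-frame $(E;r_0,r_1,r_2)$ in $B$, define
$$q_+=r_0p_Er_0^*,\qquad q_-=r_1p_Er_1^*+r_2p_Er_2^*,\qquad q=q_++q_- .$$
Here $q_+$ and $q_-$ are orthogonal projections in $A^{**}$.

**Proposition 3.1.** *Let $\omega_+,\omega_-$ be states on $A$ that agree on $B$. Let $a\in A$ be a contraction, $F\subset M(B)$ a finite set, and $\varepsilon>0$. There are a 3-frame $(E;r_0,r_1,r_2)$ in $B$ and a self-adjoint $H\in A$ such that:*

* (i) *$\|[H,f]\|<\varepsilon$ for $f\in F$;*
* (ii) *$\|q\,e^{-iH}ae^{iH}q-\omega_+(a)q_+-\omega_-(a)q_-\|<\varepsilon$;*
* (iii) *for every self-adjoint contraction $y\in A$ with $y=qyq$, there is a self-adjoint contraction $K\in A$ with $\|Kq-y\|<\varepsilon$ and $\|[K,f]\|<\varepsilon$ for $f\in F$.*

*Proof.* By nondegeneracy, $\omega=\omega_\pm|_B$ is a state. Let $\Theta$ be given by Lemma 2.3 for $\omega$, $F$ and $\delta=\varepsilon/4$. We work in
$$D=\ell^\infty(A^{**})/c_0(A^{**}),$$
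which contains $A^{**}$ as the constant sequences. Dropping the index $n$ from a sequence denotes its class in $D$.

*Step 1: three excising projections.* Choose increasing finite sets $X_n\subset A$ such that $\bigcup X_n$ is dense in $A$ and $\bigcup(X_n\cap B)$ is dense in $B$. Put $Y_n=X_n\cup\{1\}$ and
$$\sigma_n=\sum_{x\in Y_n}(\omega_++\omega_-)(x^*\,\cdot\,x).$$
Apply Lemma 2.2 three times in succession, always with $\eta=1/n$ and the functional $\sigma_n$:

* in $B$, to $\omega$ and the set $X_n\cap B$, obtaining $E_n^0$ and $e_n^0$;
* in $A$, to $\omega_+$ and the set $X_n\cup\{x^*e_n^0x:x\in Y_n\}$, obtaining $E_n^+$ and $e_n^+$;
* in $A$, to $\omega_-$ and the set $X_n\cup\{x^*e_n^0x,\ x^*e_n^+x:x\in Y_n\}$, obtaining $E_n^-$.

Let $P_n^\alpha$ be the support projection of $E_n^\alpha$. For $(\alpha,\beta)\in\{(0,+),(0,-),(+,-)\}$ and $x\in Y_n$,
$$\|P_n^\alpha xP_n^\beta\|^2\le\|P_n^\beta x^*e_n^\alpha xP_n^\beta\|\le\omega_\beta(x^*e_n^\alpha x)+\tfrac1n<\tfrac2n .$$
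Thus $P^0,P^+,P^-$ are orthogonal projections in $D$, and $P^\alpha AP^\beta=0$ for $\alpha\ne\beta$. Moreover,
$$P^\pm xP^\pm=\omega_\pm(x)P^\pm\quad(x\in A),\qquad P^0bP^0=\omega(b)P^0\quad(b\in B).$$
Hence $P=P^0+P^++P^-$ satisfies $PbP=\omega(b)P$ for all $b\in B$, and Lemma 2.3 applies to $P$.

*Step 2: a rotation.* Choose a 3-frame $(E_n;r_{0,n},r_{1,n},r_{2,n})$ in $E_n^0$, with associated projections $q_{\pm,n}$ and $q_n$. The positive contractions
$$g_{+,n}=r_{0,n}r_{0,n}^*,\qquad g_{-,n}=r_{1,n}r_{1,n}^*+r_{2,n}r_{2,n}^*$$
lie in $E_n^0$, are orthogonal, and satisfy $g_{\pm,n}q_{\pm,n}=q_{\pm,n}$. Apply (F3) in $A$, with $e$ a nonzero positive element of $E_n^\pm$. This gives $v_{\pm,n}\in A$ with
$$v_{\pm,n}^*v_{\pm,n}=(2g_{\pm,n}-1)_+,\qquad v_{\pm,n}=P_n^\pm v_{\pm,n}P_n^0 .$$

In $D$, the element $v=v_++v_-$ is a contraction, and
$$v=(P^++P^-)vP^0,\qquad v^*vq=q,\qquad vq_\pm=P^\pm vq_\pm .$$
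By Step 1,
$$qv^*avq=\omega_+(a)q_++\omega_-(a)q_- .\tag{1}$$

The self-adjoint contraction $y_0=v+v^*\in PDP$ satisfies $y_0q=vq$ and $y_0^2q=q$. With $Y=\frac\pi2y_0$, this gives $e^{iY}q=ivq$.

Put $H=\frac\pi2\Theta(y_0)$. It is represented by a sequence of self-adjoint elements $H_n\in A$, and $\|[H,f]\|\le\pi\delta/2$ for $f\in F$. Since $Y$ commutes with $P$,
$$(e^{iH}-e^{iY})P=i\int_0^1e^{isH}(H-Y)P\,e^{i(1-s)Y}\,ds .$$
Hence $\|e^{iH}q-ivq\|\le\pi\delta/2$. Together with (1), this bounds the expression in (ii), computed in $D$, by $\pi\delta<\varepsilon$. So (i) and (ii) hold for $H_n$ and the $n$th frame, for all large $n$.

*Step 3: property (iii).* Suppose that (iii) fails for the $n$th frame for infinitely many $n$. Choose a counterexample $y_n$ for each such $n$, and put $y_n=0$ otherwise. Then $y=qyq\in PDP$.

By Lemma 2.3, $\Theta(y)$ is a self-adjoint contraction in $\ell^\infty(A)/c_0(A)$ with $\|\Theta(y)q-y\|\le\delta$ and $\|[\Theta(y),f]\|\le\delta$ for $f\in F$. Lift it to self-adjoint contractions $K_n\in A$. For large $n$, these contradict the choice of $y_n$.

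Thus (i)–(iii) all hold for sufficiently large $n$. ∎

## 4. Recovering one element from another

In this section $B$ is simple. We first show that any contraction of $A$ can be approximately encoded by two contractions supported on an arbitrarily small hereditary subalgebra of $B$.

**Lemma 4.1.** *Let $E\subset B$ be a nonzero hereditary subalgebra, $t\in A$ a contraction, and $\varepsilon>0$. There are contractions $w,z\in\overline{EAE}$ and finitely many $c_l,d_l\in B$, with $\sum c_l^*c_l\le1$ and $\sum d_l^*d_l\le1$, such that*
$$v=\sum_lc_l^*wd_l\quad\text{satisfies}\quad\|v^*zv-t\|<\varepsilon .$$

The map $x\mapsto\sum c_l^*xd_l$ is contractive on every C\*-algebra containing $B$. In particular, $v$ is a contraction.

*Proof.* Put $\delta=\varepsilon/7$. By nondegeneracy and (F3), there are $b_1,\dots,b_m\in EB$ such that $g=\sum b_j^*b_j\le1$ and $\|gtg-t\|<\delta$.

Take an $m$-frame $(E';r_1,\dots,r_m)$ in $E$. By (F3) again, there are finitely many $c_l\in E'B$ such that $h=\sum c_l^*c_l\le1$ and $\sum_j\|hb_j-b_j\|<\delta$. Put $d_l=\sum_jr_jc_lb_j$. The frame relations give
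$$r_j^*d_l=c_lb_j,\qquad \sum_ld_l^*d_l=\sum_jb_j^*hb_j\le1 .$$
Choose a positive contraction $e\in E$ with $\sum_j\|er_j^*-r_j^*\|<\delta$ and $\sum_j\|eb_j-b_j\|<\delta$.

For isometries $s_1,\dots,s_m\in M(A)$ with orthogonal ranges, set
$$w_0=\sum_js_jr_j^*,\qquad v_0=\sum_js_jb_j .$$
Then $w_0^*w_0=\sum r_jr_j^*\le1$ and $v_0^*v_0=g$. Also
$$\sum_lc_l^*w_0d_l=\sum_{j,l}c_l^*s_jc_lb_j .$$
If the $s_j$ almost commute with the $c_l^*$, this is close to $\sum_js_jhb_j$. So by (F4) we can choose the $s_j$ to commute so nearly with $e$ and the $c_l^*$ that
$$\|ew_0-w_0\|<\delta,\qquad\|ev_0-v_0\|<\delta,\qquad\Big\|\sum_lc_l^*w_0d_l-v_0\Big\|<\delta .$$

Put $w=ew_0$ and $z=ev_0tv_0^*e$. These are contractions in $\overline{EAE}$. We have $\|v-v_0\|<2\delta$ and $\|z-v_0tv_0^*\|<2\delta$. Hence $\|v^*zv-gtg\|<6\delta$, and the lemma follows. ∎

Fix the constant $\kappa=10^{-3}$.

**Proposition 4.2.** *Let $a,t\in A$ be contractions with $\operatorname{dist}(a,B)\ge\frac12$. Let $F\subset B$ be finite and $\varepsilon>0$. There are self-adjoint $H,K\in A$, with $\|[H,f]\|<\varepsilon$ and $\|[K,f]\|<\varepsilon$ for $f\in F$, such that $u=e^{iH}e^{i\kappa K}$ has the following property. If $D\supset A$ is a C\*-algebra and $C\subset D$ is any subalgebra containing $uBu^*$, then*
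$$\operatorname{dist}(a,C)\le\kappa^2\quad\Longrightarrow\quad\operatorname{dist}(t,C)<\tfrac14 .$$

*Proof.* We may assume $\varepsilon\le\kappa^2/2$.

*Two states.* The real or the imaginary part of $a$ has distance at least $\frac14$ from $B$. By Hahn–Banach, there is a hermitian functional $\chi$ on $A$ of norm one with $\chi|_B=0$ and $|\chi(a)|\ge\frac14$.

Let $\chi=\chi_+-\chi_-$ be its Jordan decomposition. Since $B$ contains an approximate unit of $A$, we have $\|\chi_+\|=\|\chi_-\|=\frac12$. The states $\omega_\pm=2\chi_\pm$ agree on $B$, and
$$\lambda=\omega_+(a)-\omega_-(a)\quad\text{satisfies}\quad|\lambda|\ge\tfrac12 .$$

*The unitary.* Proposition 3.1 gives $H$ and a frame $(E;r_0,r_1,r_2)$. Put
$$a_1=e^{-iH}ae^{iH},\qquad t_1=e^{-iH}te^{iH},\qquad J=\omega_+(a)q_++\omega_-(a)q_- .$$
Apply Lemma 4.1 to $E$ and $t_1$. This gives $w,z,c_l,d_l$ and $v$ with $\|v^*zv-t_1\|<\kappa$. Set
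$$x=\tfrac12\,r_0(wr_1^*+zr_2^*),\qquad y=x+x^* .$$
Then $x\in A$ is a contraction with $x=q_+xq_-$. So $y=qyq$ is a self-adjoint contraction, and $[J,y]=\lambda(x-x^*)$. Let $K$ be given by Proposition 3.1(iii) for this $y$.

*The element $a_2=u^*au$.* Taylor's formula for $s\mapsto e^{-isK}a_1e^{isK}$ gives
$$\|a_2-a_1-i\kappa[a_1,K]\|\le2\kappa^2 .$$
From $\|qa_1q-J\|<\varepsilon$ and $\|Kq-y\|<\varepsilon$ we get $\|q[a_1,K]q-[J,y]\|<4\varepsilon$. Therefore
$$\|qa_2q-J-i\kappa\lambda(x-x^*)\|\le2\kappa^2+\varepsilon+4\kappa\varepsilon\le3\kappa^2.\tag{2}$$

Choose a positive contraction $e\in E$ with $\|ewe-w\|<\kappa$ and $\|eze-z\|<\kappa$. Put $\rho_j=r_je\in B$. Then $\rho_0=q_+\rho_0$, and $\rho_j=q_-\rho_j$ for $j=1,2$. Multiplying (2) on both sides by these elements shows that each of
$$\rho_0^*a_2\rho_1-\tfrac{i\kappa\lambda}2\,ewe,\qquad
\rho_0^*a_2\rho_2-\tfrac{i\kappa\lambda}2\,eze,\qquad
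\rho_1^*a_2\rho_0+\tfrac{i\kappa\lambda}2\,ew^*e\tag{3}$$
has norm at most $3\kappa^2$.

*Recovering $t$.* Let $C$ be as in the statement, with $\operatorname{dist}(a,C)\le\kappa^2$. Put $C'=u^*Cu$, taking the exponentials in $\tilde D$. Then $B\subset C'$ and $\operatorname{dist}(a_2,C')\le\kappa^2$. So each $\rho_i^*a_2\rho_j$ has distance at most $\kappa^2$ from $C'$.

By (3), each of $w,z,w^*$ has distance less than
$$\frac{2}{\kappa|\lambda|}\cdot4\kappa^2+\kappa\le17\kappa$$
from $C'$. The same holds for $v=\sum c_l^*wd_l$ and $v^*=\sum d_l^*w^*c_l$, because the maps involved are contractive and preserve $C'$.

Since $C'$ is an algebra, $v^*zv$ has distance at most $(1+17\kappa)^3-1$ from $C'$. Finally, $\|u^*tu-t_1\|\le2\kappa$. Hence
$$\operatorname{dist}(t,C)=\operatorname{dist}(u^*tu,C')\le(1+17\kappa)^3-1+3\kappa<\tfrac14 .\qquad∎$$

## 5. Proof of Theorem A

Let $\mathcal X$ be the space of embeddings $B\to A$ with the point-norm topology. If $(b_j)$ is dense in the unit ball of $B$, then $\sum_j2^{-j}\|\psi(b_j)-\psi'(b_j)\|$ is a complete metric on $\mathcal X$.

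Call an open set $U\subset\mathcal X$ *accessible* if the following holds. For every nondegenerate $\psi\in\mathcal X$ and every neighbourhood $N$ of $\psi$, there is a continuous path of unitaries $(u_s)_{s\in[0,1]}$ in $\tilde A$ with
$$u_0=1,\qquad \operatorname{Ad}u_s\circ\psi\in N\ \text{ for all }s,\qquad \operatorname{Ad}u_1\circ\psi\in U .$$
When checking accessibility, we identify $B$ with $\psi(B)$.

**Lemma 5.1.** *Let $U_1,U_2,\dots$ be accessible. There is a continuous path of unitaries $(u_s)_{s\ge0}$ in $\tilde A$ with $u_0=1$ such that $\operatorname{Ad}u_s\circ\iota$ converges to a nondegenerate $\varphi\in\bigcap_nU_n$.*

*Proof.* Add to the list the sets $\{\psi:\operatorname{dist}(x,\psi(B)A)<1/m\}$, for $m\geq1$ and $x$ in a countable dense subset of $A$. They are open and contain every nondegenerate embedding, so they are accessible. Their intersection consists of nondegenerate embeddings.

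Put $\psi_0=\iota$ and $N_0=\mathcal X$. Suppose we have a unitary conjugate $\psi_{n-1}$ of $\iota$ and an open neighbourhood $N_{n-1}$ of it. Move along a unitary path, staying in $N_{n-1}$, to some $\psi_n\in U_n\cap N_{n-1}$. Choose an open ball $N_n$ about $\psi_n$, of radius less than $2^{-n}$, whose closure lies in $U_n\cap N_{n-1}$.

Concatenate the unitary paths, multiplying each on the right by the unitary already reached. The resulting path of embeddings eventually stays in each $N_n$. It therefore converges to a point of $\bigcap\overline{N_n}\subset\bigcap U_n$. ∎

We now define two countable families of accessible sets. The first is used only when $B$ is simple.

### The first family

Let $S$ be a countable dense subset of the unit ball of $A$. For $a,t\in S$, let $G(a,t)$ be the set of $\psi\in\mathcal X$ with the following property: every subalgebra $C$ with $\psi(B)\subset C\subset A$ and $\operatorname{dist}(a,C)\le\kappa^2$ satisfies $\operatorname{dist}(t,C)\le\frac12$. Define the open set
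$$U(a,t)=\{\psi:\operatorname{dist}(a,\psi(B))<\tfrac12\}\ \cup\ \operatorname{int}G(a,t).$$

We check that it is accessible. If $\operatorname{dist}(a,B)<\frac12$, use the constant path. Otherwise, take $H,K$ from Proposition 4.2 and put $u_s=e^{isH}e^{is\kappa K}$. Then $\|[u_s,f]\|<2\varepsilon$ for $f\in F$. For suitable $F$ and $\varepsilon$, the path therefore stays in the given neighbourhood.

It remains to show that $\psi'=\operatorname{Ad}u_1|_B$ is an interior point of $G(a,t)$. If not, there are $\psi_n\to\psi'$ and subalgebras $C_n$ with $\psi_n(B)\subset C_n\subset A$ such that
$$\operatorname{dist}(a,C_n)\le\kappa^2,\qquad\operatorname{dist}(t,C_n)>\tfrac12 .$$
In $D=\ell^\infty(A)/c_0(A)$, let $C$ consist of the classes of bounded sequences $(c_n)$ with $c_n\in C_n$. This subalgebra contains $\psi'(B)$, and it satisfies $\operatorname{dist}(a,C)\le\kappa^2$ and $\operatorname{dist}(t,C)\ge\frac12$. That contradicts Proposition 4.2.

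### The second family

We denote matrix amplifications of maps by the same letters. For each $k$, let $S_k$ be a countable dense subset of the self-adjoint elements of norm one in $M_k(A)$. For $a\in S_k$, fix $\lambda_a\in\{1,-1\}$ in the spectrum of $a$. For $n\ge1$, define the open set
$$W(k,a,n)=\{\psi:\ \|\psi(b)^*(a-\lambda_a)\psi(b)\|<1/n\ \text{ for some }b\in M_k(B)\text{ with }\|b\|=1\}.$$

To check accessibility, let $F\subset B$ be finite and $\varepsilon>0$. Apply Proposition 3.1 to the inclusion $M_k(B)\subset M_k(A)$ with the following data:

* $\omega_+=\omega_-$ is a state taking the value $\lambda_a$ at $a$;
* the finite set consists of $1\otimes F$ and the matrix units $e_{ij}\otimes1$.

Let $h\in A$ be the $(1,1)$ entry of the resulting $H$. Then $\|[h,f]\|<\varepsilon$ for $f\in F$. Since $1\otimes h=\sum_i(e_{i1}\otimes1)H(e_{1i}\otimes1)$, we also have $\|H-1\otimes h\|\le k\varepsilon$.

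Put $u_s=e^{ish}$ and $b=r_0e$, where $e\in E_+$ has norm one. Then $\|b\|=1$ and $qb=b$. Proposition 3.1(ii) gives
$$\big\|b^*\big((1\otimes u_1)^*a(1\otimes u_1)-\lambda_a\big)b\big\|<(2k+1)\varepsilon .$$
For large $F$ and small $\varepsilon$, the path stays in the given neighbourhood and ends in $W(k,a,n)$.

### Conclusion

Apply Lemma 5.1 to these families, and identify $B$ with $\varphi(B)$.

*Proof of (1).* Let $C$ be a closed subalgebra with $B\subsetneq C\subset A$. By Riesz's lemma, there is $c\in C$ with $\|c\|=1$ and $\operatorname{dist}(c,B)>\frac34$. Choose $a\in S$ with $\|a-c\|<\kappa^2$.

Then $\operatorname{dist}(a,B)>\frac12$, so $\varphi\in G(a,t)$ for every $t\in S$. Hence every contraction of $A$ has distance at most $\frac12$ from $C$. By Riesz's lemma again, $C=A$.

*Proof of (2).* We recall Hamana's theorem [Ham]. The envelope $I(B)$ is an injective C\*-algebra containing $\tilde B$ as a unital C\*-subalgebra, and the identity is the only unital completely positive (u.c.p.) map on $I(B)$ fixing $\tilde B$. Injectivity and this rigidity characterize the envelope among operator system extensions.

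Extend the inclusion $\tilde B\subset I(B)$ to a u.c.p. map $\Psi\colon\tilde A\to I(B)$. By the multiplicative domain argument, $\Psi$ is a $B$-bimodule map.

Let $a\in S_k$ and $n\geq1$. Since $\varphi\in W(k,a,n)$, there is $b\in M_k(B)$ of norm one with
$$\|b^*\Psi(a)b-\lambda_ab^*b\|<1/n.$$
As $n$ is arbitrary, $\|\Psi(a)\|=1$. So $\Psi$ is isometric on the self-adjoint part of every $M_k(A)$. Considering $\begin{pmatrix}0&x\\x^*&0\end{pmatrix}$ shows that $\Psi$ is completely isometric on $A$.

Let $(e_n)$ be an approximate unit of $M_k(B)$, and hence of $M_k(A)$. For $x\in M_k(\tilde A)$,
$$\|x\|=\sup_n\|e_nx\|=\sup_n\|e_n\Psi(x)\|\le\|\Psi(x)\| .$$
Thus $\Psi$ is a unital complete isometry on $\tilde A$.

A u.c.p. map on $I(B)$ that fixes $\Psi(\tilde A)$ fixes $\tilde B$, and so it is the identity. Therefore $(I(B),\Psi)$ is an injective envelope of $\tilde A$. It follows that $\Psi$ extends to a unital complete order isomorphism $I(A)\to I(B)$. Such a map between C\*-algebras is a \*-isomorphism, and its inverse extends $\varphi$.

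Finally, let $\Lambda\colon A\to A$ be completely positive and fix $B$. It fixes an approximate unit of $A$, so it is contractive. It therefore extends to a u.c.p. map on $\tilde A$, and then on $I(A)\cong I(B)$. This extension fixes $\tilde B$, so it is the identity. ∎

## 6. Proofs of the corollaries

Kirchberg algebras absorb $\mathcal O_\infty$ [KP], so Theorem A applies to them. Their nonzero hereditary subalgebras are again Kirchberg algebras. A nonzero hereditary subalgebra of $\mathcal O_2$ is isomorphic to $\mathcal O_2$ if it is unital, and to $\mathcal O_2\otimes\mathbb K$ otherwise (see [Ro, Chapter 4]).

**Proof of Corollary B.** For (a), embed $B$ in $\mathcal O_2$ by [KP] and put $A=\overline{B\mathcal O_2B}$. The inclusion $B\subset A$ is nondegenerate, and $A$ is unital exactly when $B$ is. Apply Theorem A. The image $\varphi(B)$ is proper because $A$ is nuclear and $B$ is not.

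For (b), every separable nuclear C\*-algebra is KK-equivalent to a Kirchberg algebra [Ro, Proposition 8.4.5]. So there are a Kirchberg algebra $A_0$ and an invertible class in $KK(B,A_0)$. By Kirchberg's existence theorem, every KK-class from a separable exact C\*-algebra to a Kirchberg algebra is induced by an embedding (see [Ga, Theorem A]). Let $\iota\colon B\to A_0$ induce our class.

Put $A=\overline{\iota(B)A_0\iota(B)}$. This is a full hereditary subalgebra of $A_0$, so $\iota\colon B\to A$ is a nondegenerate KK-equivalence. Apply Theorem A. The unitary path gives a homotopy from $\iota$ to $\varphi$, so $\varphi$ is a KK-equivalence. ∎

**Proof of Corollary C.** If (a) holds, then $\Gamma$ is non-amenable. So $C^*_r(\Gamma)$ is simple, exact and non-nuclear, and Corollary B gives (b). Clearly (b) implies (c).

Assume (c), and let $B=C^*_r(\Gamma)$ be maximal in a Kirchberg algebra $A$. Then $B$ is exact. A one-dimensional C\*-subalgebra of $A$ lies in a two-dimensional one, so $\Gamma$ is nontrivial.

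Let $I$ be a nonzero closed ideal of $B$, and put $J=\overline{IAI}$. Then $B+J$ is a C\*-algebra having $J$ as an ideal. Since $J$ is purely infinite and $B$ has a faithful trace, $J\not\subset B$. Maximality gives $B+J=A$, and simplicity of $A$ then gives $J=A$. So an approximate unit of $I$ is an approximate unit of $A$, which forces $I=B$. This proves (a).

For the last assertion, every countable exact non-amenable group has a free minimal amenable Cantor action whose crossed product is a Kirchberg algebra [RS]. Apply Theorem A to the canonical embedding. ∎

**Proof of Corollary D.** For (a), embed $B$ in $\mathcal O_2$ and apply Theorem A(2) to $B\subset\overline{B\mathcal O_2B}$.

For (b), embed $B$ unitally in the Calkin algebra. A separable C\*-subalgebra of a simple C\*-algebra lies in a separable simple C\*-subalgebra [Bl]. So $B$ lies unitally in a separable simple C\*-algebra $D$. The algebra $A=D\otimes\mathcal O_2$ is separable, simple and $\mathcal O_\infty$-absorbing, and it contains both $B$ and $\mathcal O_2$ unitally. Applying Theorem A(2) twice gives $I(B)\cong I(A)\cong I(\mathcal O_2)$. ∎

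We leave open whether every non-simple separable exact C\*-algebra has a minimal ambient nuclear C\*-algebra.

## References

* [AAP] C. Akemann, J. Anderson, G. Pedersen, *Excising states of C\*-algebras*, Canad. J. Math. 38 (1986).
* [AGG] T. Amrutam, E. Glasner, Y. Glasner, *Crossed products of dynamical systems; rigidity vs. strong proximality*, arXiv:2404.09803.
* [Ar] W. Arveson, *Notes on extensions of C\*-algebras*, Duke Math. J. 44 (1977).
* [BCH] M. Bekka, M. Cowling, P. de la Harpe, *Some groups whose reduced C\*-algebra is simple*, Publ. Math. IHÉS 80 (1994).
* [Bl] B. Blackadar, *Weak expectations and nuclear C\*-algebras*, Indiana Univ. Math. J. 27 (1978).
* [BO] N. Brown, N. Ozawa, *C\*-algebras and finite-dimensional approximations*, Amer. Math. Soc., 2008.
* [Ga] J. Gabe, *Classification of $\mathcal O_\infty$-stable C\*-algebras*, arXiv:1910.06504.
* [Ham] M. Hamana, *Injective envelopes of C\*-algebras*, J. Math. Soc. Japan 31 (1979); *Injective envelopes of operator systems*, Publ. RIMS 15 (1979).
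* [Has] K. Hasegawa, *Boundary rigidity for free product C\*-algebras*, arXiv:1708.08260.
* [KK] M. Kalantar, M. Kennedy, *Boundaries of reduced C\*-algebras of discrete groups*, J. Reine Angew. Math. 727 (2017).
* [KOS] A. Kishimoto, N. Ozawa, S. Sakai, *Homogeneity of the pure state space of a separable C\*-algebra*, Canad. Math. Bull. 46 (2003).
* [KP] E. Kirchberg, N. C. Phillips, *Embedding of exact C\*-algebras in the Cuntz algebra $\mathcal O_2$*, J. Reine Angew. Math. 525 (2000).
* [KR] E. Kirchberg, M. Rørdam, *Non-simple purely infinite C\*-algebras*, Amer. J. Math. 122 (2000).
* [LS] V. Lafforgue, M. de la Salle, *Noncommutative $L^p$-spaces without the completely bounded approximation property*, Duke Math. J. 160 (2011).
* [Oz] N. Ozawa, *Boundaries of reduced free group C\*-algebras*, Bull. London Math. Soc. 39 (2007).
* [Ro] M. Rørdam, *Classification of nuclear, simple C\*-algebras*, Encyclopaedia Math. Sci. 126, Springer, 2002.
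* [RS] M. Rørdam, A. Sierakowski, *Purely infinite C\*-algebras arising from crossed products*, Ergodic Theory Dynam. Systems 32 (2012).
* [S1] Y. Suzuki, *Group C\*-algebras as decreasing intersection of nuclear C\*-algebras*, Amer. J. Math. 139 (2017).
* [S2] Y. Suzuki, *Minimal ambient nuclear C\*-algebras*, arXiv:1510.05592.
* [S3] Y. Suzuki, *Non-amenable tight squeezes by Kirchberg algebras*, arXiv:1908.02971.
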